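# Iterated monodromy groups of Thurston maps are amenable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the iterated monodromy group of every postcritically finite branched covering of the sphere is amenable. In particular this holds for every postcritically finite rational map. For rational maps the result was known when the Julia set is not the whole sphere. The proof renormalizes a conformally invariant Dirichlet energy of maps into the unit sphere of the regular representation.

## 1. Introduction

A *Thurston map* is an orientation-preserving branched covering $f:S^2\to S^2$ of degree $d\ge2$ whose postcritical set $P=\bigcup_{n\ge1}f^n(\mathrm{Crit}\,f)$ is finite. The group $\pi_1(S^2\setminus P,t)$ acts by monodromy on $\bigsqcup_n f^{-n}(t)$. Its quotient by the kernel of this action is the *iterated monodromy group* $\mathrm{IMG}(f)$; see [N].

**Previous results.** Amenability of iterated monodromy groups has been an open question since their introduction (see the introduction of [MNZ]).

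- Bartholdi and Virág [BV] proved it for the basilica map $z^2-1$.
- Bartholdi, Kaimanovich and Nekrashevych [BKN] proved it for all postcritically finite polynomials.
- Nekrashevych, Pilgrim and D. Thurston [NPT], using [JNS], proved it for rational maps with "crochet" Julia sets.
- The strongest result is due to Matte Bon, Nekrashevych and Zheng [MNZ]. A finitely generated contracting self-similar group is Liouville, hence amenable, if its limit space has Ahlfors-regular conformal dimension strictly less than 2. This covers sub-hyperbolic rational maps whose Julia set is not the whole sphere.

The last criterion cannot apply when the limit space is a sphere. Among rational maps with Julia set $\widehat{\mathbb C}$, the only amenable examples we know of in the literature are the Lattès maps, whose groups are virtually abelian. Other such maps can have groups of exponential growth [HM].

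**Theorem.** *The iterated monodromy group of every Thurston map is amenable.*

No expansion is assumed, and Thurston obstructions, including Levy cycles, are allowed. The theorem settles the remaining case for postcritically finite rational maps. It also covers all expanding Thurston maps, whose conformal dimension can exceed 2 [HP].

A sub-hyperbolic rational map with Julia set $\widehat{\mathbb C}$ is postcritically finite. Together with [MNZ], the theorem therefore gives amenability for all sub-hyperbolic rational maps. We make no claim about the Liouville property, or about general contracting groups.

**Method.** Rogers and Teplyaev [RT, §6] constructed a conformally invariant Dirichlet form on the basilica Julia set. Its key property is that transporting a function by an inverse branch multiplies the energy by an exact factor, there $1/\sqrt2$. We likewise use an energy renormalized by the dynamics, defined on maps into the unit sphere of a multiple of $\ell^2(\mathrm{IMG}(f))$, combining the inverse branches by a tensor product. A factor less than 1 would give amenability at once. On the sphere, the invariant energy is the Dirichlet integral, and the factor is exactly 1.

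The missing strict inequality is Proposition 5: a tensor product of many maps of small energy is never close to minimizing, unless its energy in the interior is small.

Equivariant maps into the sphere of the regular representation, and the construction in Lemma 1(b), come from Besson, Courtois and Gallot [BCG]. Song [S] studies their energy on punctured surfaces. The tensor product plays the role of entropy subadditivity in [BV] and [K]. Section 5 uses ideas from the proof of Thurston's theorem [DH] and from [P]. That section is not needed for rational maps.

## 2. Setting

Write $G=\mathrm{IMG}(f)$, $M=S^2\setminus P$, $M'=f^{-1}(M)\subset M$ and $p=|P|$. If $p\le2$ then $G$ is cyclic, so assume $p\ge3$. The finite set $Q=M\setminus M'$ is nonempty, because $\chi(M')=d\chi(M)$.

Call a loop in $M$ *inert* if all its lifts under all iterates of $f$ are closed. This depends only on its free homotopy class. The inert loops form the kernel of $\pi_1(M)\to G$, and

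$$\text{a loop is inert}\iff\text{all its $f$-lifts are closed and inert.}\tag{1}$$

Let $\widehat M\to M$ be the regular covering with deck group $G$. For a connected open set $V\subset M$, let $G_V$ be the image of $\pi_1(V)$ in $G$, defined up to conjugacy.

Fix a complex structure $\sigma_0$ on $S^2$ and put $\sigma_{k+1}=f^*\sigma_k$. Give $X_k=(M,\sigma_k)$ and $X_k'=(M',\sigma_k)$ their complete hyperbolic metrics. Each $X_k$ has area $A=2\pi(p-2)$, and $f:X'_{k+1}\to X_k$ is a holomorphic covering, hence a local isometry. If $f$ is rational, take $\sigma_0$ standard, so that all $X_k$ coincide.

For $x\in X_k$ put $\iota(x)=\sinh(\text{injectivity radius at }x)$. We use three standard facts, with constants independent of $k$.

**(H1) Thick–thin decomposition** [B, Ch. 4]. The function $\log\iota$ is 1-Lipschitz. For $0<c<1$, the components of $\{\iota<c\}$ are a horoball neighbourhood of each cusp and an annular neighbourhood of each simple closed geodesic whose length $\ell$ satisfies $\sinh(\ell/2)<c$. Each boundary curve has length at most $2c$, and the total area is at most $6pc$. Closed geodesics of length at most 1 are multiples of simple ones. These simple ones are disjoint, and there are at most $p-3$ of them.

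**(H2) Packing.** The set $\{\iota\ge c\}$ is compact. By the area bound, it is covered by at most $\nu(c,r)$ balls of radius $r$ centred in it. In particular its components have diameter at most some $R(c)$.

**(H3) Expansion.** For $x\in M'$, let $\|Df(x)\|$ be measured from the metric of $X_{k+1}$ to that of $X_k$. It equals the ratio at $x$ of the metrics of $X'_{k+1}$ and $X_{k+1}$. With $u=\log\coth\big(\tfrac12\operatorname{dist}_{X_{k+1}}(x,Q)\big)$,

$$1<\frac{\sinh u}{u}\le\|Df(x)\|\le e^u .$$

Indeed, the preimage of $M'$ in the universal cover of $X_{k+1}$ is contained in a once-punctured disc, and contains the ball of radius $\operatorname{dist}(x,Q)$ about a lift of $x$. The Schwarz lemma gives both bounds.

## 3. An energy preserved by the dynamics

Call a covering $Y\to M$ *free* if it is a finite or countable disjoint union of copies of $\widehat M$. A *state* on $X_k$ is a real function $\xi\in W^{1,2}_{\rm loc}(Y)$ on some free covering, with the lifted complex structure, such that

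$$\sum_{y\text{ over }x}\xi(y)^2=1\ \text{ for a.e. }x,\qquad \mathcal E(\xi):=\int_Y|\nabla\xi|^2<\infty .$$

Over a disc, we view $\xi$ as a map into the unit sphere of the real Hilbert space $\ell^2(\text{sheets})$. Its derivatives are then orthogonal to $\xi$. The *energy measure* $\mu_\xi(B)$ is the integral of $|\nabla\xi|^2$ over the preimage of $B\subset M$.

Let $E_k$ be the infimum of $\mathcal E$ over all states on $X_k$. A state on $X_k$ is *$\delta$-minimal* if $\mathcal E(\xi)\le E_k+\delta$.

**Lemma 1.** *(a) If $E_0=0$, then $G$ is amenable. (b) Every $X_k$ has a state of energy at most $A$.*

*Proof.* (a) A state $\xi$ on $\widehat M\times I$ defines an equivariant map $\Xi$ from $\widehat M$ to the unit sphere of $\ell^2(G\times I)$, by $\Xi(z)(g,i)=\xi(g^{-1}z,i)$. Fix a finite generating set $S\ni1$ of $G$, a small disc $B\subset\widehat M$, and a connected, relatively compact smooth domain $\Omega\supset SB$.

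By the Poincaré inequality, the mean $v$ of $\Xi$ on $\Omega$ satisfies $\int_\Omega|\Xi-v|^2\le C\mathcal E(\xi)$. Integrating over $B$ and $sB$ shows that $\big||v|-1\big|$ and $|sv-v|$, for $s\in S$, are $O(\mathcal E(\xi)^{1/2})$. So a multiple of the regular representation has almost invariant vectors, and $G$ is amenable [BHV, App. G].

(b) Write $X_k=\pi_1(M)\backslash\mathbb H$, let $\Delta$ be a fundamental domain, and let $\mathcal K=\ker(\pi_1(M)\to G)$. Define $\xi>0$ by

$$\xi(z)^2=\int_{\mathcal K\Delta}e^{-2\operatorname{dist}(z,w)}dw\Big/\int_{\mathbb H}e^{-2\operatorname{dist}(z,w)}dw .$$

The denominator is a finite constant. The function $\xi$ descends to $\widehat M$, and its squares sum to 1 on each fibre. Since $\log\xi$ is 1-Lipschitz, $\mathcal E(\xi)\le\int_{\widehat M}\xi^2=A$. ∎

**Lemma 2.** *Each state $\xi$ on $X_{k+1}$ determines a state $T\xi$ on $X_k$ with $\mu_{T\xi}=f_*\mu_\xi$. In particular, $\mathcal E(T\xi)=\mathcal E(\xi)$ and $E_k\le E_{k+1}$. If $\xi$ is a state on $X_{k+n}$, then over any disc $D\subset X_k$,*

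$$T^n\xi=\omega\otimes\bigotimes_g(\xi\circ g),\tag{2}$$

*where $\omega$ is a constant unit vector and $g$ runs over the inverse branches of $f^n$ on $D$.*

*Proof.* Let $\xi$ be defined on $Y$. Let $Y^T$ be the set of tuples $(y_1,\dots,y_d)\in Y^d$ whose projections to $M$ list the points of $f^{-1}(x)$ for some $x\in M$. The map to $x$ makes $Y^T$ a covering of $M$. A lift of a loop $\gamma$ to $Y^T$ is closed exactly when all $f$-lifts of $\gamma$ are closed and inert. By (1), $Y^T$ is free. Put

$$T\xi(y_1,\dots,y_d)=(d!)^{-1/2}\,\xi(y_1)\cdots\xi(y_d).$$

This gives (2) for $n=1$, with $\omega$ the uniform unit vector on the set of orderings. The general case follows by iteration.

For maps $\xi_i$ into real unit spheres, the relation $\partial\xi_i\perp\xi_i$ gives

$$|\nabla(\xi_1\otimes\dots\otimes\xi_N)|^2=\sum_i|\nabla\xi_i|^2.\tag{3}$$

Conformal invariance of the Dirichlet integral now yields $\mu_{T\xi}(B)=\mu_\xi(f^{-1}B)$. Finally, $\mu_\xi(Q)=0$, so the total energies agree. ∎

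An almost minimal state has little energy on regions whose group is amenable.

**Lemma 3.** *Let $U\subset X_k$ be open, with $G_V$ amenable for every component $V$ of $U$. Let $\varphi:X_k\to[0,1]$ be Lipschitz with compact support in $U$. Then every $\delta$-minimal state $\xi$ satisfies*

$$\mu_\xi\{\varphi=1\}\le\delta+3\int|\nabla\varphi|^2 .$$

*Proof.* We first construct a function $\zeta$ on $\widehat M$ which, over a neighbourhood of $\operatorname{supp}\varphi$, has unit norm on fibres and energy less than a given $\varepsilon>0$. Only finitely many components $V$ meet $\operatorname{supp}\varphi$, and we treat each separately.

Let $\widehat V$ be a component of the preimage of $V$, with deck group $H\cong G_V$. Choose $\psi\in C_c^\infty(\widehat V)$ with $\sum_{h\in H}\psi(hy)^2=1$ over a neighbourhood $V_0$ of $V\cap\operatorname{supp}\varphi$. The set $S=\{h:h\operatorname{supp}\psi\cap\operatorname{supp}\psi\neq\emptyset\}$ is finite. For a finite nonempty $\Phi\subset H$, put

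$$\zeta(y)=\Big(\frac1{|\Phi|}\sum_{h\in\Phi}\psi(hy)^2\Big)^{1/2}$$

on $\widehat V$, and put $\zeta=0$ on the other components over $V$.

Over $V_0$ this has unit norm on fibres. It equals the constant $|\Phi|^{-1/2}$ at every $y$ such that $hy\in\operatorname{supp}\psi$ for some $h$ with $Sh\subset\Phi$. Its energy over $V_0$ is therefore at most

$$\frac{|\{h\in\Phi:Sh\not\subset\Phi\}|}{|\Phi|}\int|\nabla\psi|^2,$$

which is arbitrarily small for suitable Følner sets $\Phi$.

Now put $\theta=\pi\varphi/2$. The state $(\cos\theta)\xi\oplus(\sin\theta)\zeta$ on $Y\sqcup\widehat M$ has energy density

$$\cos^2\theta\,|\nabla\xi|^2+\sin^2\theta\,|\nabla\zeta|^2+|\nabla\theta|^2 .$$

Its energy is at least $\mathcal E(\xi)-\delta$. Hence $\int\sin^2\theta\,d\mu_\xi\le\delta+\varepsilon+\frac{\pi^2}4\int|\nabla\varphi|^2$. Let $\varepsilon\to0$. ∎

**Corollary 4.** *There is $C_0=C_0(p)$ such that, for every $k$, every $\delta$-minimal state $\xi$ on $X_k$, and $0<c\le1/30$:*

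*(a) $\mu_\xi\{\iota\le c\}\le\delta+C_0c$.*

*(b) If $\Gamma$ is a union of simple closed geodesics of length at most $c$, and $U$ is a union of components $V$ of $X_k\setminus\Gamma$ with $G_V$ amenable, then $\mu_\xi(U)\le2\delta+C_0c$.*

*(c) For each $\eta>0$ there is $r=r(c,\eta)>0$ such that $\mu_\xi(B(x,r))\le\delta+\eta$ whenever $\iota(x)\ge c$.*

*Proof.* Put $\theta_c=\min(1,\log_+(\iota/c))$. It has compact support, and by (H1), $\int|\nabla\theta_c|^2\le17pc$ for $c\le1/10$.

Apply Lemma 3 to $(1-\theta_c)\theta_{c'}$ on $\{\iota<3c\}$, whose components have cyclic fundamental groups, and let $c'\to0$. This gives (a), even for $c\le1/10$.

For (b), note that $\iota<c$ on $\Gamma$. Apply Lemma 3 to $\theta_c1_U$, add the bound (a) for $3c$, and enlarge $C_0$.

For (c), apply Lemma 3 to a logarithmic cutoff in the embedded disc $B(x,\operatorname{arsinh}c)$. ∎

## 4. Tensor products are not minimizing

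Let $\mathbb D$ be the unit disc with its Euclidean metric. It is essential that the constant below does not depend on the number of factors.

**Proposition 5.** *For all $a,A>0$ there is $\kappa\in(0,1]$ with the following property. Let $\xi_1,\dots,\xi_N$ be $W^{1,2}$ maps from $\mathbb D$ into the unit spheres of separable real Hilbert spaces. Put $\Psi=\bigotimes_i\xi_i$ and $\varepsilon_i=\int_{\mathbb D}|\nabla\xi_i|^2$. Suppose that*

$$\int_{\mathbb D}|\nabla\Psi|^2\le A,\qquad\int_{\frac12\mathbb D}|\nabla\Psi|^2\ge a,\qquad\max_i\varepsilon_i\le\kappa .$$

*Then there is a $W^{1,2}$ map $\Psi'$, into the same unit sphere and with the same boundary values as $\Psi$, such that*

$$\int_{\mathbb D}|\nabla\Psi'|^2\le\int_{\mathbb D}|\nabla\Psi|^2-\kappa .$$

*Proof.* By (3), $\sum\varepsilon_i\le A$, so $\sum\varepsilon_i^2\le A\kappa$. The letter $C$ denotes absolute constants.

*Step 1: reduction to almost harmonic factors.* Let $h_i$ be the Hilbert-space-valued harmonic function with the boundary values of $\xi_i$. Put $\beta_i=\int|\nabla(\xi_i-h_i)|^2$, so that $\int|\nabla h_i|^2=\varepsilon_i-\beta_i$. If $b_n$ are the Fourier coefficients of the boundary values, then

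$$1-|h_i(0)|^2=\sum_{n\ne0}|b_n|^2\le\sum_n|n||b_n|^2=\frac1{2\pi}\int|\nabla h_i|^2 .$$

Precomposing with automorphisms of $\mathbb D$ gives $|h_i|^2\ge1-\varepsilon_i/2\pi$ everywhere. Hence

$$\int\Big|\nabla\frac{h_i}{|h_i|}\Big|^2\le\frac{\varepsilon_i-\beta_i}{1-\varepsilon_i/2\pi}\le\varepsilon_i-\beta_i+\varepsilon_i^2 .$$

So $\bigotimes_i h_i/|h_i|$ lowers the energy by at least $\sum\beta_i-A\kappa$. We may therefore assume

$$\sum_i\beta_i\le(A+1)\kappa.\tag{4}$$

*Step 2: regularized derivatives.* Fix a smooth $\varphi:\mathbb D\to[0,1]$, equal to 1 on $\frac12\mathbb D$ and supported in $\frac34\mathbb D$. For $\alpha=1,2$ put

$$v_{i\alpha}=\varphi\,\big(\partial_\alpha h_i-\langle\partial_\alpha h_i,\xi_i\rangle\xi_i\big).$$

Then $v_{i\alpha}\perp\xi_i$. Interior estimates give $|\nabla h_i|^2+|\nabla^2h_i|^2\le C\varepsilon_i$ on $\frac34\mathbb D$. Using $\varepsilon_i\le1$ and $\partial_\alpha\xi_i\perp\xi_i$, we obtain

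$$|v_{i\alpha}|^2\le C\varepsilon_i,\qquad\int|\nabla v_{i\alpha}|^2\le C\varepsilon_i,\qquad|v_{i\alpha}-\varphi\,\partial_\alpha\xi_i|\le|\partial_\alpha(h_i-\xi_i)|.\tag{5}$$

For $I\subset\{1,\dots,N\}$ put

$$\xi_I=\bigotimes_{i\in I}\xi_i,\qquad v_{I\alpha}=\sum_{i\in I}v_{i\alpha}\otimes\xi_{I\setminus\{i\}},$$

with each factor in its own position, $\xi_\emptyset=1$ and $v_{\emptyset\alpha}=0$. The summands are orthogonal to each other and to $\xi_I$. Thus $v_{I\alpha}\perp\xi_I$ and $|v_{I\alpha}|^2\le CA$.

Let $\partial$ be either partial derivative, and let $(\partial v_{i\alpha})^\perp$ be the component orthogonal to $\xi_i$. Since $\langle\partial v_{i\alpha},\xi_i\rangle=-\langle v_{i\alpha},\partial\xi_i\rangle$,

$$\partial v_{I\alpha}=\sum_i(\partial v_{i\alpha})^\perp\otimes\xi_{I\setminus\{i\}}-\Big(\sum_i\langle v_{i\alpha},\partial\xi_i\rangle\Big)\xi_I+\sum_{i\ne j}v_{i\alpha}\otimes\partial\xi_j\otimes\xi_{I\setminus\{i,j\}},$$

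where the indices run over $I$. In each term, the factor in position $l$ is either parallel or orthogonal to $\xi_l$. Terms with different sets of orthogonal positions are orthogonal. Therefore

$$|\partial v_{I\alpha}|^2\le\sum_i|\partial v_{i\alpha}|^2+3\Big(\sum_i|v_{i\alpha}|^2\Big)\Big(\sum_j|\partial\xi_j|^2\Big),$$

and $\int|\nabla v_{I\alpha}|^2\le C(A+A^2)$.

*Step 3: a direction of descent.* Let $J$ be the complement of $I$, and put

$$W_I=\sum_{\alpha=1}^2v_{I\alpha}\otimes v_{J\alpha}.$$

This field has compact support and is pointwise orthogonal to $\Psi=\xi_I\otimes\xi_J$. By Step 2, $\int|\nabla W_I|^2\le C_A$, where $C_A$ depends only on $A$.

Let $m_i$ be the $2\times2$ matrix with entries $\langle v_{i\alpha},\partial_\gamma\xi_i\rangle$, and use the Hilbert–Schmidt inner product on matrices. Expanding, and using $\langle\xi_I,v_{I\alpha}\rangle=\langle\xi_J,v_{J\alpha}\rangle=0$ and the derivatives of these identities, gives

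$$\langle\nabla\Psi,\nabla W_I\rangle=-2\sum_{\alpha,\gamma}\langle v_{I\alpha},\partial_\gamma\xi_I\rangle\langle v_{J\alpha},\partial_\gamma\xi_J\rangle=-2\sum_{i\in I,\,j\in J}\langle m_i,m_j\rangle .$$

Average over all subsets $I$. An ordered pair $i\ne j$ has $i\in I$ and $j\in J$ with probability $1/4$. So, with $m=\sum_i m_i$, some $W=W_I$ satisfies

$$\int\langle\nabla\Psi,\nabla W\rangle\le-\frac12\int|m|^2+\frac12\sum_i\int|m_i|^2.\tag{6}$$

By (5), $\sum_i\int|m_i|^2\le C\sum\varepsilon_i^2\le CA\kappa$. By (4), (5) and Cauchy–Schwarz,

$$\int\operatorname{tr}m\ge\int\varphi|\nabla\Psi|^2-\Big(\sum\varepsilon_i\Big)^{1/2}\Big(\sum\beta_i\Big)^{1/2}\ge a-\sqrt{A(A+1)\kappa}.$$

Also $(\int\operatorname{tr}m)^2\le2\pi\int|m|^2$. So if $\kappa$ is small in terms of $a$ and $A$, the right side of (6) is at most $-b$, where $b=a^2/(32\pi)$.

Put $t=b/C_A$ and $\Psi'=(\Psi+tW)/|\Psi+tW|$. Since $W\perp\Psi$, we have $|\Psi+tW|\ge1$, so normalizing does not increase the energy. Hence

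$$\int|\nabla\Psi'|^2\le\int|\nabla\Psi|^2-2tb+t^2C_A=\int|\nabla\Psi|^2-b^2/C_A .$$

It remains to require $\kappa\le b^2/C_A$. ∎

## 5. Degenerating complex structures

For a general Thurston map the surfaces $X_k$ may degenerate. We show that they split into pieces, each of which either has a virtually abelian group or is expanded by the dynamics.

A simple closed curve is *essential* if it is neither null-homotopic nor homotopic to a puncture. A *multicurve* is a possibly empty family of disjoint, pairwise non-isotopic essential curves in $M$, taken up to isotopy.

**Lemma 6.** *There is $L\in(0,1]$ with the following property. For all $n\ge1$ and $s>0$ there are arbitrarily large $k$ and a multicurve $\Gamma$ (depending on $k$) such that, in each of $X_k,\dots,X_{k+n}$, the geodesics of $\Gamma$ have length at most $s$ and all other simple closed geodesics have length at least $L$.*

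*Proof.* For some $K$ there is a $K$-quasiconformal map $X_0\to X_1$ isotopic to the identity rel $P$. Lifting by $f^k$ gives such a map $X_k\to X_{k+1}$, with the same $K$. By Wolpert's inequality (see [DH, §7]), geodesic lengths change by a factor of at most $K$ from $X_k$ to $X_{k+1}$.

Let $l_j(k)$ be the minimum of 1 and the length of the $j$-th shortest simple closed geodesic of $X_k$, with value 1 if there is none. By (H1), $l_{p-2}\equiv1$. Let $r\ge0$ be least such that $L:=\inf_kl_{r+1}(k)>0$.

If $r=0$, take $\Gamma=\emptyset$. Otherwise there are arbitrarily large $k$ with $K^nl_r(k)<\min(s,L)$. Let $\Gamma$ consist of the $r$ shortest simple closed geodesics of $X_k$. They stay shorter than $\min(s,L)$ through $X_{k+n}$, and no $X_j$ has more than $r$ simple closed geodesics shorter than $L$. ∎

Fix this $L$. Say that $\Gamma$ is *$s$-thin in $X_k$* if the two length conditions of Lemma 6 hold in $X_k$. In that case, realize $\Gamma$ by geodesics of $X_k$. Since $f$ is a local isometry of degree $d$, (H1) gives:

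$(*)$ *The components of $f^{-1}(\Gamma)$ are simple closed geodesics of $X'_{k+1}$ of length at most $ds$. They include every simple closed geodesic of $X'_{k+1}$ shorter than $L$.*

Call $\Gamma$ *invariant* if the components of $f^{-1}(\Gamma)$ that are essential in $M$ represent exactly the isotopy classes in $\Gamma$.

**Lemma 7.** *There is $s_0>0$ such that, for every $k$, a multicurve that is $s_0$-thin in $X_k$ and $X_{k+1}$ is invariant.*

*Proof.* The inclusion $X'_{k+1}\to X_{k+1}$ decreases lengths. So if $ds_0<L$, every essential component of $f^{-1}(\Gamma)$ is isotopic to a curve of $\Gamma$.

Conversely, let $\gamma\in\Gamma$. The modulus of its collar in $X_{k+1}$ tends to infinity as $s_0\to0$. Some concentric subannulus avoids $Q$ and has at least $1/(|Q|+1)$ of this modulus. For small $s_0$, its core curve is shorter than $L$ in $X'_{k+1}$, by the Schwarz lemma. This curve is essential in $M$, hence in $M'$. By $(*)$ it is isotopic to a component of $f^{-1}(\Gamma)$. ∎

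Let $\Gamma$ be invariant, and call the components of $M\setminus\Gamma$ *pieces*. Each has negative Euler characteristic, so there are at most $p-2$ of them.

An isotopy of $M$ carries $f^{-1}(\Gamma)$ to a curve system containing $\Gamma$, whose other curves are null-homotopic or peripheral in their pieces. Consequently, for each piece $Z$ there is exactly one component $Z^*$ of $M'\setminus f^{-1}(\Gamma)$ whose fundamental group maps onto a conjugate of $\pi_1(Z)$ in $\pi_1(M)$. All remaining components have cyclic image in $\pi_1(M)$.

Put $F(Z)=f(Z^*)$, which is a piece, and let $\deg Z$ be the degree of $f:Z^*\to F(Z)$. These depend only on the isotopy class of $\Gamma$. Call $Z$ *active* if it is periodic under $F$ and the product of the degrees along its cycle exceeds 1. If $\Gamma=\emptyset$, the only piece is $M$, and it is active.

**Lemma 8.** *If $Z$ is not active, then $G_Z$ is virtually abelian.*

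*Proof.* For a piece $Z$ with base point $t$, let $\Lambda_Z\le\pi_1(Z,t)$ be the finite-index subgroup of loops whose $f$-lifts are all closed. For $w\in f^{-1}(t)$, let $V(w)$ be the component of $f^{-1}(Z)$ containing $w$. Lifting at $w$ defines a homomorphism $\tau_w:\Lambda_Z\to G_{V(w)}$.

By (1), $\bigcap_w\ker\tau_w$ consists exactly of the inert loops in $\pi_1(Z,t)$. So a finite-index subgroup of $G_Z$ embeds in $\prod_wG_{V(w)}$. Each $G_{V(w)}$ is cyclic, or else $V(w)=Z_1^*$ for a piece $Z_1$ with $F(Z_1)=Z$, in which case $G_{V(w)}\cong G_{Z_1}$.

If $Z$ is not periodic, then neither is any such $Z_1$. Induction on the length of the longest backward $F$-orbit proves the lemma for non-periodic pieces.

Now let $(Z_j)$ be a cycle with $F(Z_{j-1})=Z_j$ and all degrees equal to 1. Exactly one preimage $w_j$ of the base point of $Z_j$ lies in $Z_{j-1}^*$. For every other preimage $w$, the group $G_{V(w)}$ is virtually abelian by the previous case. Choose a finite-index subgroup of $\Lambda_{Z_j}$ on which every $\tau_w$ with $w\ne w_j$ has abelian image. Let $b$ bound the indices of these subgroups in the groups $\pi_1(Z_j)$.

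Let $\Pi_j$ be the intersection of all subgroups of index at most $b$ in $\pi_1(Z_j)$. It has finite index, and every homomorphism $\pi_1(Z_j)\to\pi_1(Z_{j-1})$ maps $\Pi_j$ into $\Pi_{j-1}$. Let $\mathcal C$ be the set of loops in $M$ freely homotopic to a commutator $[\alpha,\beta]$ with $\alpha,\beta\in\Pi_j$ for some $j$.

All $f$-lifts of such a commutator are closed, and the lifts at $w\ne w_j$ are inert. Since $f:Z_{j-1}^*\to Z_j$ is a homeomorphism, lifting at $w_j$ induces, after a change of base point, a homomorphism $\pi_1(Z_j)\to\pi_1(Z_{j-1})$. So the lift at $w_j$ belongs to $\mathcal C$.

Thus every $f$-lift of a loop in $\mathcal C$ is closed, and is either inert or in $\mathcal C$. By induction, all lifts under all iterates are closed. Hence $\mathcal C$ consists of inert loops, and $\Pi_j$ has abelian image in $G$. ∎

From now on, the pieces in $X_j$ are those cut out by the geodesic representatives of $\Gamma$ in $X_j$.

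**Lemma 9.** *For each $c>0$ there are $s_1\in(0,s_0]$ and $\lambda>1$ with the following property. Let $\Gamma$ be $s_1$-thin in $X_k,\dots,X_{k+p}$. Let $x_j=f^j(x_0)\in X_{k+p-j}$ satisfy $\iota(x_j)\ge c$ for $0\le j\le p$, and let $x_0$ lie in an active piece. Then $\|Df^p(x_0)\|\ge\lambda$.*

*Proof.* Put $b=\min(c,L/5)$. Choose $s_1\le s_0$ with $ds_1<\operatorname{arsinh}b$. By (H3) there is $\lambda>1$ such that $\|Df(x)\|\ge\lambda$ whenever $\operatorname{dist}(x,Q)\le R(b)+2$.

*Claim.* Let $\Gamma$ be $s_1$-thin in $X_i$ and $X_{i+1}$. Let $x\in M'$ lie in the piece $Z$ of $X_{i+1}$, with $\iota(x)\ge c$ and $\|Df(x)\|<\lambda$. Then

$$f(x)\in F(Z)\qquad\text{and}\qquad\chi(Z)=\deg Z\cdot\chi(F(Z)).$$

To prove this, put $Z_b=Z\cap\{\iota\ge b\}$. By (H1) and the choice of constants, $Z_b$ is a compact connected surface obtained from $Z$ by removing an annular neighbourhood of each end. It contains $x$ and has diameter at most $R(b)$, so $\operatorname{dist}(Z_b,Q)>2$. By (H3), the metric of $X'_{i+1}$ is at most twice that of $X_{i+1}$ on $Z_b$.

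No component of $f^{-1}(\Gamma)$ meets $Z_b$. Otherwise, having length at most $ds_1$, it would lie in an embedded disc of $X_{i+1}$ disjoint from $Q$. That is impossible for a closed geodesic of $X'_{i+1}$. So $Z_b$ lies in one component $V$ of $M'\setminus f^{-1}(\Gamma)$.

Each boundary curve of $Z_b$ is homotopically nontrivial and has length at most $4b<L$ in $X'_{i+1}$. If it were not peripheral in $V$, its geodesic representative would lie inside $V$, contradicting $(*)$. So it cuts off an annular end of $V$. This annulus does not contain the interior of $Z_b$, since $\pi_1(Z_b)$ is nonabelian and injects into $\pi_1(M)$.

Therefore $V$ is $Z_b$ with annuli attached. It follows that $V=Z^*$ and $\chi(Z^*)=\chi(Z)$, which proves the claim.

If $\|Df(x_j)\|<\lambda$ for all $j<p$, apply the claim around the cycle of the piece $Z$ containing $x_0$. The cycle has length less than $p$. We get $\chi(Z)=D\chi(Z)$, where $D>1$ is the product of the degrees, contradicting $\chi(Z)<0$. So one step expands by at least $\lambda$, and by (H3) no step contracts. ∎

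For a rational map one may take $\Gamma=\emptyset$ in what follows. The conclusion of Lemma 9 is then immediate from (H3) and compactness of $\{\iota\ge c\}$.

## 6. Proof of the theorem

Suppose that $G$ is not amenable. By Lemmas 1 and 2,

$$0<E_0\le E_1\le E_2\le\dots\le A .$$

**Constants.** Make the following choices, in order.

1. Choose $0<c_0\le1/30$ with $C_0c_0\le E_0/4$, and put $r_0=\frac12\operatorname{arsinh}c_0$. If $\iota(y)\ge c_0$, then $B(y,r_0)$ is an embedded disc. Identify it conformally with $\mathbb D$, sending $y$ to 0. Then $\frac12\mathbb D$ corresponds to $B(y,r_1)$, where $r_1$ depends only on $r_0$.
2. Put $a=E_0/(2\nu(c_0,r_1))$. Take $\kappa=\kappa(a,A)$ from Proposition 5, and put $\delta=\min(E_0,\kappa)/4$.
3. Choose $0<c_1\le1/30$ with $C_0c_1\le\kappa/4$, and put $c=c_1e^{-2r_0}$. Take $s_1$ and $\lambda$ from Lemma 9 for this $c$, and put $s=\min(s_1,c)$.
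4. Take $r=r(c,\kappa/4)$ from Corollary 4(c). Choose an integer $m\ge1$ with $r_0\lambda^{-m}\le r$, and put $n=pm$.
5. By Lemma 6 and the convergence of $(E_k)$, choose $k$ and $\Gamma$ so that $\Gamma$ is $s$-thin in $X_k,\dots,X_{k+n}$ and $E_{k+n}<E_k+\delta$. By Lemma 7, $\Gamma$ is invariant.

Choose a state $\xi$ on $X_{k+n}$ with $\mathcal E(\xi)\le\min(E_k+\delta,A)$. By Lemma 2, $T^j\xi$ is $\delta$-minimal on $X_{k+n-j}$ for every $0\le j\le n$.

**One inverse branch carries definite energy.** Put $\Psi=T^n\xi$. By Corollary 4(a),

$$\mu_\Psi\{\iota\ge c_0\}\ge E_0-\delta-C_0c_0\ge E_0/2 .$$

By (H2) there is $y\in X_k$ with $\iota(y)\ge c_0$ and $\mu_\Psi(B(y,r_1))\ge a$.

On $D=B(y,r_0)$, the state $\Psi$ is the tensor product (2), and the factor $\xi\circ g$ has energy $\mu_\xi(gD)$. If all these energies were at most $\kappa$, Proposition 5 would let us modify $\Psi$ over $D$ and lower its energy by $\kappa>\delta$. This contradicts $\delta$-minimality. So some inverse branch $g$ of $f^n$ satisfies

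$$\mu_\xi(gD)>\kappa.\tag{7}$$

**Its images stay in thick parts of active pieces.** For $0\le j\le n$, put $D_j=f^j(gD)\subset X_{k+n-j}$. By Lemma 2 and (7),

$$\mu_{T^j\xi}(D_j)>\kappa .$$

Inverse branches decrease hyperbolic lengths, so $D_j$ has diameter at most $2r_0$. By Corollary 4(a), $\mu_{T^j\xi}\{\iota\le c_1\}\le\kappa/2$. Hence $D_j$ meets $\{\iota>c_1\}$, and by (H1) we have $\iota\ge c$ on all of $D_j$.

On the geodesics of $\Gamma$ we have $\iota\le\sinh(s/2)<c$. So the connected set $D_j$ lies in a single piece. By Lemma 8 and Corollary 4(b), the pieces that are not active have total $\mu_{T^j\xi}$-measure at most $2\delta+C_0s\le3\kappa/4$. Therefore $D_j$ lies in an active piece.

**The contradiction.** Apply Lemma 9 to each of the $m$ blocks of $p$ steps. It gives $\|Df^n\|\ge\lambda^m$ at every point of $gD$, so $gD\subset B(g(y),r)$. Since $\iota(g(y))\ge c$, Corollary 4(c) gives

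$$\mu_\xi(gD)\le\delta+\kappa/4\le\kappa/2 .$$

This contradicts (7). Hence $G$ is amenable. ∎
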